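\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{exa}{Example}[section]
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Pp}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\hL}{\widehat L}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{Random walks on nilpotent groups driven by\\ arbitrary symmetric measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

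\begin{document}
\maketitle

\begin{abstract}
To a symmetric probability measure $\mu$ on a group of polynomial growth we attach an explicit function $\Psi$ on a torus, built from Lie brackets of independent commutative random walks. With no assumption on the shape or the tails of $\mu$, we show that for every doubling function $V$, the return probability $\mu^{(2n)}(e)$ is of order $1/V(n)$ if and only if $\int e^{-n\Psi}$ is. Outside the doubling range, the two quantities agree up to a change of time by a power of their logarithm. An example on the Heisenberg group shows that such a loss does occur. Under a condition of Feller type, the return probability is comparable to the inverse volume of a convex body determined by the truncated second moments of $\mu$. This extends the theorem of Saloff-Coste and Zheng on measures supported on powers of generators.
\end{abstract}

\section{Introduction}

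On $\Z^d$, the return probability of a symmetric random walk is an integral over a torus, whatever the law of the steps. On a nilpotent group, the known sharp estimates are proved one family of measures at a time, by finding a geometry adapted to each family.

A basic example is the theorem of Saloff-Coste and Zheng \cite[Theorems 1.2 and 1.8]{SCZ}. Let $S=(s_i)_1^k$ generate a nilpotent group, and let $\mu_{S,a}$ give to $s_i^{m}$ a mass proportional to $(1+|m|)^{-1-\alpha_i}$. If the $s_i$ with $\alpha_i<2$ generate a subgroup of finite index, then $\mu_{S,a}^{(n)}(e)$ is of order $n^{-D}$, where $D$ is computed from a weighted commutator filtration. The purpose of this paper is to treat all symmetric measures, on all groups of polynomial growth.

We write $f\asymp g$ when $f/g$ stays between two positive constants. We write $f\simeq g$ when constants are also allowed in front of the variable. A function $V:[1,\infty)\to(0,\infty)$ is \emph{doubling} if it is non-decreasing and $V(2t)/V(t)$ is bounded.

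\subsection{The symbol of a measure}

Let $N$ be a finitely generated torsion-free nilpotent group of class at most $\ell$. The logarithm embeds $N$ in its rational Lie algebra, and \emph{we identify $g$ with $\log g$}. Thus $gh$ is the group product, $g+h$ is the sum in the Lie algebra, and $g^m=mg$. Square brackets always denote Lie brackets, with
$$[x_1]=x_1,\qquad [x_1,\dots,x_j]=[x_1,[x_2,\dots,x_j]].$$
The Lie ring $L$ generated by $N$ is isomorphic to $\Z^d$ as an additive group. Its dual $\hL=\operatorname{Hom}(L,\R/\Z)$ is a torus, which we equip with its Haar probability measure $d\xi$.

Let $\mu$ be a symmetric probability measure on $N$. Let $g_1,g_2,\dots$ be independent with law $\mu$, and let $n(t)$ be an independent Poisson process of rate $1$. Set
$$Z_t=g_1\cdots g_{n(t)},\qquad X_t=g_1+\dots+g_{n(t)},\qquad p(t)=\Pp(Z_t=e).$$
The walk $X$ is commutative. It satisfies
$$\E e^{2\pi i\xi(X_t)}=e^{-t\psi(\xi)},\qquad \psi(\xi)=\sum_g\mu(g)\big(1-\cos 2\pi\xi(g)\big).$$

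\begin{defin}\label{def-symbol}
Let $X^1,X^2,\dots$ be independent copies of $X$. For $\xi\in\hL$ and $t>0$, set
$$\sigma_t(\xi)^2=\sum_{j=1}^\ell\E\Big(1-\cos2\pi\xi\big([X^1_t,\dots,X^j_t]\big)\Big).$$
The \emph{symbol} $\Psi$ of $\mu$ and the associated integral $w$ are
$$\Psi(\xi)=\sup_{t>0}\frac{\sigma_t(\xi)^2}{t},\qquad w(t)=\int_{\hL}e^{-t\Psi(\xi)}\,d\xi.$$
\end{defin}

Now let $G$ be a finitely generated group of polynomial growth. By Gromov's theorem \cite{Gro}, it has a normal subgroup $N$ of finite index of the above type. Fix a set $\cT\ni e$ of coset representatives. For $x\in\cT$ and $g\in G$, write $xg=c(x,g)\,x_g$ with $c(x,g)\in N$ and $x_g\in\cT$.

Given a symmetric probability measure $\mu$ on $G$, let $\mu_N$ be the law of $c(x,g)$ when $x$ is uniform in $\cT$ and $g$ is independent with law $\mu$. This measure is symmetric, because the involution $(x,g)\mapsto(x_g,g^{-1})$ preserves the law of the pair and inverts $c(x,g)$. The functions $\Psi$ and $w$ of $\mu$ are defined to be those of $\mu_N$.

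\subsection{The case of $\Z^d$}

When $\ell=1$ we have $\sigma_t^2=1-e^{-t\psi}$. Hence $\Psi=\psi$, and $w=p$ is the Fourier inversion formula.

On $\Z$, Griffin, Jain and Pruitt \cite{GJP} estimated the return probability in terms of truncated second moments, under Feller's condition of stochastic compactness. Griffin \cite{Gri} developed the matrix normalization needed in higher dimension. Theorem \ref{th-main} below is a nilpotent substitute for Fourier inversion, and Theorem \ref{th-convex} is a nilpotent counterpart of these estimates.

\subsection{The main result in its simplest form}

\begin{theo}\label{th-main}
Let $G$ be a finitely generated group of polynomial growth, and let $\mu$ be any symmetric probability measure on $G$ with generating support.
\begin{itemize}
\item[(i)] For every doubling function $V$,
$$\mu^{(2n)}(e)\asymp \frac1{V(n)}\quad\Longleftrightarrow\quad \int_{\hL}e^{-n\Psi(\xi)}\,d\xi\asymp\frac1{V(n)}.$$
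Moreover, $\mu^{(2n)}(e)=O(1/V(n))$ if and only if $w(n)=O(1/V(n))$.
\item[(ii)] The sequences $\log\mu^{(2n)}(e)/\log n$ and $\log w(n)/\log n$ have the same upper limit and the same lower limit in $[-\infty,0]$.
\end{itemize}
\end{theo}

In particular, the theorem characterizes the symmetric measures whose return probability is of order $n^{-D}$, or of order $n^{-D}(\log n)^{-D'}$.

\begin{exa}
Consider simple random walk on the Heisenberg group with its two standard generators $a,b$. Write $\|\cdot\|$ for the distance to the nearest integer. The term $j=2$ of $\sigma_t(\xi)^2$ is of order $\min\{1,t^2\|\xi([a,b])\|^2\}$. So $\Psi(\xi)\asymp\|\xi(a)\|^2+\|\xi(b)\|^2+\|\xi([a,b])\|$ and $w(t)\asymp t^{-2}$, as expected.
\end{exa}

Theorem \ref{th-main} follows from two inequalities which hold at every time and for every measure. Their constants do not even depend on the dimension of $N$.

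\begin{theo}\label{th-quant}
For each $\ell$ there are constants $C,\kappa\ge1$ with the following property. Let $N$ be finitely generated, torsion-free and nilpotent of class at most $\ell$, and let $\mu$ be a symmetric probability measure on $N$. Then, for all $t>0$ and all integers $h\ge2$,
\begin{align}
p(h^\kappa t)&\le\max\{C\,w(t),\;2^{-h}p(t)\},\label{up}\\
w(h^\kappa t)&\le\max\{C\,p(t),\;2^{-h}w(t)\}.\label{low}
\end{align}
Consequently,
\begin{equation}\label{logs}
p\Big(t\Big[\log_2\frac4{w(t)}\Big]^{2\kappa}\Big)\le Cw(t),\qquad
w\Big(t\Big[\log_2\frac4{p(t)}\Big]^{2\kappa}\Big)\le Cp(t).
\end{equation}
\end{theo}

One would like to have $p\simeq w$ for every $\mu$. This is false, even for measures supported on powers of generators, and a power of the logarithm is needed in the second inequality of (\ref{logs}).

\begin{theo}\label{th-counter}
On the discrete Heisenberg group there is a symmetric probability measure with generating support, carried by the powers of three elements, such that for all $A>0$ and $0\le\beta<1/2$,
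$$\limsup_{t\to\infty}\;\frac{1}{p(t)}\,w\Big(At\Big[\log_2\frac4{p(t)}\Big]^{\beta}\Big)=\infty.$$
\end{theo}

We do not determine the best value of $\kappa$. Nor do we know whether some other explicit symbol gives an estimate without loss for all measures.

\subsection{Convex bodies and the value of $V$}

Let $\mu$ be a symmetric probability measure on $N$. Put $\mathfrak n=L\otimes\R$ and fix a Euclidean structure on it. For $\zeta\in\mathfrak n^*$ and $t\ge1$, set
$$Q(\zeta)=|\zeta|^2+\sum_g\mu(g)\min\{1,\zeta(g)^2\},$$
$$K_t=\{x\in\mathfrak n:\ |\zeta(x)|\le1\text{ whenever }Q(\zeta)\le1/t\},$$
$$B_t=\conv\{[x_1,\dots,x_j]:\ 1\le j\le\ell,\ x_1,\dots,x_j\in K_t\}.$$

\begin{theo}\label{th-convex}
Assume that the support of $\mu$ generates $N$, and that for some $\lambda>1$,
\begin{equation}\label{F}
Q(\zeta/\lambda)\le Q(\zeta)/2\quad\text{for all $\zeta$ in a neighborhood of $0$}.
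\end{equation}
Then $t\mapsto\vol(B_t)$ is doubling and $\mu^{(2n)}(e)\asymp1/\vol(B_n)$.
\end{theo}

In dimension one, (\ref{F}) is a form of Feller's condition. It requires neither monotonicity nor regular variation.

For measures supported on powers of generators, the volume is easy to compute. Let $s_1,\dots,s_k$ generate a group $G$ of polynomial growth. Let $\mu_1,\dots,\mu_k$ be symmetric probability measures on $\Z$ with generating supports, and set
$$\mu=\frac1k\sum_{i=1}^k\sum_{r\in\Z}\mu_i(r)\mathbf 1_{s_i^r},\qquad Q_i(y)=\sum_r\mu_i(r)\min\{1,r^2y^2\}.$$
For large $t$, define $F_i(t)>0$ by $Q_i(1/F_i(t))=1/t$.

Let $m=[G:N]$. Form a list of vectors $v\in\mathfrak n$ with weight functions $F_v$. It consists of the vectors $xs_i^mx^{-1}$, $x\in\cT$, with weight $F_i$, and of a fixed basis of $\mathfrak n$, with weight $\sqrt t$. To a formal bracket $c=[v_1,\dots,v_j]$ of members of the list, $j\le \ell$, give the weight $F_c=F_{v_1}\cdots F_{v_j}$.

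\begin{cor}\label{cor-powers}
If each $Q_i$ satisfies {\em(\ref{F})}, then for large $n$,
$$\frac1{\mu^{(2n)}(e)}\asymp\max\big\{F_{c_1}(n)\cdots F_{c_d}(n):\ c_1,\dots,c_d\text{ is a basis of }\mathfrak n\big\}.$$
\end{cor}

\begin{exa}
For $\mu_{S,a}$, the function $F_i(t)$ is of order $t^{1/\alpha_i}$, $(t\log t)^{1/2}$ or $t^{1/2}$ according as $\alpha_i<2$, $\alpha_i=2$ or $\alpha_i>2$. When $G$ is nilpotent, the conjugates and the additional basis can be dropped from the list. Indeed, they are linear combinations of brackets of the $s_i^m$ whose weights are at least as large, up to a constant. Selecting a basis by decreasing weight then gives the exponent $D$ of \cite{SCZ}.
\end{exa}

\begin{exa}
On the Heisenberg group, with $s_1,s_2$ the standard generators and $s_3$ their commutator,
$$1/\mu^{(2n)}(e)\asymp F_1(n)F_2(n)\max\{F_1(n)F_2(n),F_3(n)\}.$$
The $\mu_i$ may be lacunary, the $F_i$ may oscillate between different powers, and the two terms of the maximum may overtake each other infinitely often.
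\end{exa}

\subsection{Earlier work}

The closest result is due to Chen, Kumagai, Saloff-Coste, Wang and Zheng \cite{CKSWZ1}. They obtain the order of $\mu^{(n)}(e)$ on groups of polynomial growth for finite convex combinations of radial measures on subgroups, with regularly varying profiles subject to an ordering condition. This covers $\mu_{S,a}$ for all $a$, so that special case of Corollary \ref{cor-powers} is not new. The same authors prove limit theorems for stable-like walks on torsion-free nilpotent groups in \cite{CKSWZ2}. Further stable-like families are treated by Saloff-Coste and Zhang \cite{SZh1,SZh2}. These works contain information that we do not address, such as near-diagonal bounds and exact constants. What is new here is that no form is prescribed for $\mu$.

General symmetric measures were studied by Tao \cite{Tao}, in arbitrary groups. He shows that polynomial growth of $\|\mu^{(n)}\|_2^{-2}$ implies the existence of a coset nilprogression which controls $\mu$ outside a set of measure $O(n^{-1+\varepsilon})$, and he proves a converse when that set is absent. The argument rests on the structure theorem for approximate groups \cite{BGT}, and it does not give a formula in terms of $\mu$. Our proofs use neither that theorem nor Freiman's.

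Several ideas are borrowed. Measuring an element by how little it moves a convolution power, and by how long its powers stay in a set, is familiar from \cite{BGT,Tao}. Sums and brackets are expressed as group words as in \cite{BG}. Lemma \ref{lem-regular} is a variant of the regularization of Bohr sets in additive combinatorics (see \cite{GS}). Lemma \ref{lem-time} uses L\'evy's reflection argument, as in decoupling theory \cite{dPG}. Brackets of independent sums occur in the Fourier-analytic proofs of local limit theorems in \cite{DH,BB}. Finally, Definition \ref{def-symbol} and Corollary \ref{cor-powers} have continuous analogues in the phase space estimates of \cite{LMN} and the volume formula of \cite{NSW}.

\subsection{Some background on random walks}

For a symmetric probability measure $\mu$ on a countable group, let $p_t$ be the law of $Z_t$, and write $p_\mu$ for $p$ when the measure must be specified. By the spectral theorem, $p$ is the Laplace transform of a probability measure on $[0,2]$. It is therefore non-increasing and log-convex. Also $p(2t)=\|p_t\|_2^2$ and $p(t)\ge e^{-t}$.

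The following standard inequalities (see \cite{PSC}) allow us to work in continuous time:
\begin{equation}\label{disc}
\mu^{(2n+2)}(e)\le2p(2n),\qquad p(4n)\le\mu^{(2n)}(e)+e^{-2n}.
\end{equation}

We also use the comparison technique of \cite{PSC}. Let $N$ have finite index in $G$. On bounded operators of $\ell^2(G)$ that commute with left translations by $N$, the formula $\Tr A=\sum_{x\in\cT}(A\delta_x)(x)$ defines a positive trace. If $A\le B$ are two such self-adjoint operators, then
\begin{equation}\label{trace}
\Tr e^{-tB}\le\Tr e^{-tA}.
\end{equation}
Indeed, with $A_s=A+s(B-A)$, the derivative of $\Tr e^{-tA_s}$ in $s$ is $-t\Tr((B-A)e^{-tA_s})\le0$. In particular, for the Dirichlet forms $\cE_\mu(f)=\frac12\sum_g\mu(g)\|f(\cdot\,g)-f\|_2^2$,
\begin{equation}\label{comp}
\cE_\nu\le C\cE_\mu\quad\Longrightarrow\quad p_\mu(Ct)\le p_\nu(t).
\end{equation}
If the support of $\mu$ generates the group, then $\cE_\nu\le C\cE_\mu$ for every finitely supported $\nu$, with $C$ depending on $\mu$ and $\nu$.

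\subsection{Background on nilpotent groups}

We need two consequences of the Mal'cev correspondence (see \cite[Chapter 6]{Seg}). There are integers $q,W\ge2$, depending only on $\ell$, for which the following hold.

\begin{itemize}
\item[(N1)] For each $n$ there are integers $c_I$, $|c_I|\le W$, such that for all $g_1,\dots,g_n\in N$,
$$q\cdot(g_1\cdots g_n)=\sum_{j=1}^\ell\ \sum_{I=(i_1,\dots,i_j)\in\{1,\dots,n\}^j}c_I\,[g_{i_1},\dots,g_{i_j}].$$
\item[(N2)] For $g_1,g_2,\ldots\in N$ and $j\le\ell$, the elements $q(g_1+g_2)$ and $q[g_1,\dots,g_j]$ belong to $N$. Each is a product of at most $W$ of the $g_i^{\pm1}$.
\end{itemize}

For (N1), consider the formal series $\log(e^{x_1}\cdots e^{x_n})$. The coefficient of $x_{i_1}\cdots x_{i_j}$ is a rational number which depends only on the order relations among $i_1,\dots,i_j$. So only finitely many coefficients occur in degrees at most $\ell$. By the Dynkin--Specht--Wever lemma, each monomial may be replaced by $j^{-1}[x_{i_1},\dots,x_{i_j}]$.

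For (N2), recall that every element of the rational Lie algebra of a finitely generated torsion-free nilpotent group has a positive multiple in the group. Apply this to $x_1+x_2$ and to the $[x_1,\dots,x_j]$ in the free nilpotent group of class $\ell$, and substitute $g_i$ for $x_i$.

\section{Semi-norms on the dual torus}\label{sec-semi}

Until the end of Section \ref{sec-lowproof}, $N$ and $\mu$ are as in Theorem \ref{th-quant}, and all constants depend only on $\ell$. For $\alpha\in\R/\Z$, put
$$\br\alpha=(1-\cos2\pi\alpha)^{1/2}=\sqrt2\,|\sin\pi\alpha|.$$
This function is even and subadditive. It satisfies $2\sqrt2\|\alpha\|\le\br\alpha\le\sqrt2\pi\|\alpha\|$, and $\br\alpha\le1$ if and only if $\|\alpha\|\le1/4$. Thus $\sigma_t$ is continuous, even and subadditive on $\hL$, the symbol $\Psi$ is lower semi-continuous, and $\psi\le\Psi\le2\ell$.

We will use the following fact:
\begin{equation}\label{divide}
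\text{if }\ \|m\alpha\|\le\beta\le1/4\ \text{ for }1\le m\le k,\ \text{ then }\ \|\alpha\|\le\beta/k.
\end{equation}
To see it, represent $\alpha$ by a real number in $[-\beta,\beta]$. If $|m\alpha|\le\beta$ and $m<k$, then $|(m+1)\alpha|\le1/2$. Hence $|(m+1)\alpha|=\|(m+1)\alpha\|\le\beta$.

\subsection{Flat characters}

Both $p$ and $w$ will be bounded below by counting characters of the following kind.

\begin{defin}
A character $\xi\in\hL$ is \emph{$t$-flat} if there is a function $\theta:N\to[0,1]$ such that $\theta(g^{-1})=\theta(g)$, $\sum_g\mu(g)\theta(g)^2\le1/t$, and
$$\|\xi([g_1,\dots,g_j])\|\le\theta(g_1)\cdots\theta(g_j)$$
whenever $j\le\ell$ and $\theta(g_i)<1$ for all $i$.
\end{defin}

\begin{pro}\label{pro-flat}
There is a constant $C_0\ge1$ such that, if a measurable set $S\subset\hL$ consists of $t$-flat characters, then $\Psi\le C_0/t$ on $S$ and $p(t/C_0)\ge|S|/4$.
\end{pro}

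\begin{proof}
Let $\xi$ be $t$-flat and let $s>0$. As $\mu$ is symmetric, we may write the steps of $Z_s$ as $\varepsilon_1g_1,\dots,\varepsilon_ng_n$, where the $\varepsilon_i$ are independent uniform signs. Condition on $n$ and on the $g_i$, and put $\theta_i=\theta(g_i)$ and $\Theta=\sum\theta_i^2$.

Suppose that $\Theta<1$. By (N1), $\xi(qZ_s)$ is congruent modulo $1$ to
$$\sum_{j=1}^\ell\sum_{I\in\{1,\dots,n\}^j}a_I\,\varepsilon_{i_1}\cdots\varepsilon_{i_j},$$
where the real numbers $a_I$ do not depend on the signs and $|a_I|\le W\theta_{i_1}\cdots\theta_{i_j}$. Every product of signs has expectation $0$ or $1$. Hence, by Khintchine's inequality,
$$\E_\varepsilon\Big(\sum_Ia_I\varepsilon_{i_1}\cdots\varepsilon_{i_j}\Big)^2\le W^2\,\E_\varepsilon\Big(\sum_i\theta_i\varepsilon_i\Big)^{2j}\le W^2(2j)^j\Theta^j.$$
It follows that $\E_\varepsilon\br{\xi(qZ_s)}^2\le C\Theta$. This bound is trivial when $\Theta\ge1$. Since $\E\Theta\le s/t$, we obtain
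\begin{equation}\label{coh}
\E\br{\xi(qZ_s)}^2\le C_0s/t.
\end{equation}

Next, pool the steps of $X^1_s,\dots,X_s^j$. The bracket $[X^1_s,\dots,X^j_s]$ has an expansion of the same kind, with coefficients $0$ or $1$, and now $\E\Theta\le js/t$. After enlarging $C_0$, the same computation gives $\sigma_s(\xi)^2\le C_0s/t$. Hence $\Psi(\xi)\le C_0/t$.

Finally, take $s=t/(2C_0)$. The map $g\mapsto qg$ is injective from $N$ to $L$. So Plancherel's formula on $L$ and (\ref{coh}) give
$$p(2s)=\|p_s\|_2^2=\int_{\hL}\big|\E e^{2\pi i\xi(qZ_s)}\big|^2d\xi\ge|S|/4.\qedhere$$
\end{proof}

\begin{lem}\label{lem-flat}
Let $\rho:N\to[0,\infty)$ satisfy $\rho(g^m)\le|m|\rho(g)$ for all $m\in\Z$, and $\sum_g\mu(g)\rho(g)^2\le1/t$. Assume that $\|\xi([g_1,\dots,g_j])\|\le1/4$ whenever $j\le \ell$ and $\rho(g_i)\le1$ for all $i$. Then $\xi$ is $(t/4)$-flat.
\end{lem}

\begin{proof}
Take $\theta=\min\{1,2\rho\}$, and let $\theta(g_i)<1$ for all $i$. For all integers $1\le m_i\le1/\rho(g_i)$,
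$$\|m_1\cdots m_j\,\xi([g_1,\dots,g_j])\|=\|\xi([g_1^{m_1},\dots,g_j^{m_j}])\|\le1/4.$$
Apply (\ref{divide}) to each $m_i$ in turn, and use $\lfloor1/\rho(g_i)\rfloor\ge1/\theta(g_i)$. If some $\rho(g_i)$ is zero, then $m_i$ is unrestricted and $\xi([g_1,\dots,g_j])=0$.
\end{proof}

\subsection{Two properties of $\sigma_t$}

The first property is that smallness of $\sigma_t$ at a single time controls the supremum which defines $\Psi$. Put $\epsilon_0=2^{-(\ell+1)/2}$.

\begin{lem}\label{lem-time}
If $\sigma_t(\xi)\le\epsilon_0$, then $\Psi(\xi)\le4^\ell/t$.
\end{lem}

\begin{proof}
For $s\ge t$ we have $\sigma_s(\xi)^2\le2\ell\le4^\ell s/t$. Let $s<t$ and fix $j\le\ell$. For $y=(y_2,\dots,y_j)\in L^{j-1}$, put
$$\phi(y)=\sum_g\mu(g)\br{\xi([g,y_2,\dots,y_j])}^2.$$
(For $j=1$ this is the constant $\psi(\xi)$.) The function $\sqrt\phi$ is even and subadditive in each variable.

With $Y_s=(X^2_s,\dots,X^j_s)$, the $j$-th term of $\sigma_s(\xi)^2$ equals
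\begin{equation}\label{jterm}
\E\big(1-e^{-s\phi(Y_s)}\big)\le4^{j-1}\frac st+\varpi,\qquad\text{where }\varpi=\Pp\big(t\phi(Y_s)>4^{j-1}\big).
\end{equation}
The same identity at time $t$ and the hypothesis give $\Pp(t\phi(Y_t)>1)\le2\epsilon_0^2=2^{-\ell}$. We claim that $\varpi\le s/t$.

Let $k=\lfloor2t/s\rfloor\ge t/s$. For $2\le a\le j$ and $1\le i\le k$, let $U^a_i,V^a_i$ be copies of $X_{s/2}$, and let $R^a$ be a copy of $X_{t-ks/2}$, all independent. Then $Y=(R^a+\sum_iU_i^a)_a$ has the law of $Y_t$. The variables $\Delta_i=(U^a_i-V^a_i)_a$ are independent, and each has the law of $Y_s$. Let $E_i$ be the event that $i$ is the first index with $t\phi(\Delta_i)>4^{j-1}$.

For $J\subset\{2,\dots,j\}$, let $Y^{i,J}$ be obtained from $Y$ by exchanging $U_i^a$ and $V^a_i$ for $a\in J$. By multilinearity,
$$\sqrt{\phi(\Delta_i)}\le\sum_J\sqrt{\phi(Y^{i,J})}.$$
So on $E_i$, one of the $2^{j-1}$ sets $J$ satisfies $t\phi(Y^{i,J})>1$. The exchange preserves the joint law. It also preserves $E_i$, since it only changes signs in $\Delta_i$. Therefore
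$$\Pp(E_i)\le2^{j-1}\,\Pp\big(E_i\cap\{t\phi(Y)>1\}\big).$$
Summing over $i$ gives $1-(1-\varpi)^k\le2^{j-1-\ell}\le1/2$. Thus $\varpi\le1/k\le s/t$, as claimed. Summing (\ref{jterm}) over $j$ now gives $\sigma_s(\xi)^2\le4^\ell s/t$.
\end{proof}

The second property is that the norm dual to $\sigma_t$ is submultiplicative for the bracket. Say that $x\in L$ is \emph{$R$-Lipschitz at time $t$} if $\br{\xi(x)}\le R\,\sigma_t(\xi)$ for all $\xi\in\hL$.

\begin{lem}\label{lem-lie}
If $x_1,\dots,x_j$ are $R$-Lipschitz at time $t$, then $[x_1,\dots,x_j]$ is $(2^\ell R)^j$-Lipschitz at time $t$.
\end{lem}

\begin{proof}
Drop the subscript $t$. Brackets of length $\ell+1$ vanish, so
$$\E\,\sigma(\xi\circ\ad_X)^2=\sum_{i=2}^\ell\E\br{\xi([X^1,\dots,X^i])}^2\le\sigma(\xi)^2.$$
By iteration, $\E\,\sigma(\xi\circ\ad_{X^1}\cdots\ad_{X^i})^2\le\sigma(\xi)^2$. Hence, if $x$ is $R$-Lipschitz,
$$\E\br{\xi([X^1,\dots,X^i,x])}^2\le R^2\sigma(\xi)^2.$$
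By the Jacobi identity, $[x,[X^1,\dots,X^i]]$ is a signed sum of $2^{i-1}$ brackets $[X^{\tau(1)},\dots,X^{\tau(i)},x]$, where each $\tau$ is a permutation. Minkowski's inequality gives
$$\sigma(\xi\circ\ad_x)^2\le\sum_{i=1}^\ell4^{i-1}R^2\sigma(\xi)^2\le(2^\ell R)^2\sigma(\xi)^2.$$
Apply this to $x_1,\dots,x_{j-1}$ in turn, and use
$$\br{\xi([x_1,\dots,x_j])}\le R\,\sigma(\xi\circ\ad_{x_1}\cdots\ad_{x_{j-1}}).\qedhere$$
\end{proof}

\section{Volume estimates}

Let $\Gamma$ be either $L$ with counting measure or $\hL$ with Haar measure. We write $kD$ for the $k$-fold sumset of $D\subset\Gamma$, and $k\cdot D$ for $\{kx:x\in D\}$.

\begin{lem}\label{lem-regular}
Let $D\subset\Gamma$ be compact and symmetric, with $0\in D$ and $|D|>0$. Let $h\ge2$ be an integer.
\begin{itemize}
\item[(i)] If $|hD|\le2^{h-1}|D|$, there is a compact set $F\subset hD$ with $|F|>0$ such that every continuous homomorphism $\chi:\Gamma\to\R/\Z$ satisfies
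$$\sup_{a\in D}\br{\chi(a)}^2\le\frac8{|F|}\int_F\br{\chi(x)}^2dx.$$
\item[(ii)] If $\Gamma=L$ and $|kD|\le2^{h-1}|D|$ for $k=12h^2$, then
$$\big|\{\xi\in\hL:\ \|\xi(a)\|\le1/4\text{ for all }a\in D\}\big|\ge\frac1{2|kD|}.$$
\end{itemize}
\end{lem}

\begin{proof}
(i) For some $1\le i<h$ we have $|(i+1)D|\le2|iD|$. Take $F=(i+1)D$. For $a\in D$ and $x\in iD$, both $x$ and $a+x$ lie in $F$, and
$$\br{\chi(a)}^2\le2\br{\chi(a+x)}^2+2\br{\chi(x)}^2.$$
Average this inequality over $x\in iD$.

(ii) Since $(17/16)^{12}>2$, there is $1\le i<12h$ such that $E=(ih)D$ satisfies $|E+hD|\le\frac{17}{16}|E|$. Thus $|(E+x)\triangle E|\le|E|/8$ for all $x\in hD$.

The function $\omega=|\widehat{\mathbf 1_E}|^2/|E|$ is a probability density on $\hL$, and $\omega\le|E|\le|kD|$. By Plancherel's formula, for $x\in hD$,
$$\int\br{\xi(x)}^2\omega(\xi)\,d\xi=\frac{|(E+x)\triangle E|}{2|E|}\le\frac1{16}.$$
Let $F$ be given by (i). By Markov's inequality, the set of those $\xi$ for which the mean of $\br{\xi(x)}^2$ over $x\in F$ is at most $1/8$ has $\omega$-mass at least $1/2$. So its Haar measure is at least $1/(2|kD|)$. By (i), each such $\xi$ satisfies $\br{\xi(a)}\le1$ for all $a\in D$.
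\end{proof}

\section{Random walk upper bounds}

This section proves (\ref{up}). Put $T=h^\kappa t$ and assume that $p(T)>2^{-h}p(t)$. We must show that $p(T)\le Cw(t)$. To do so, we extract from the law of $Z_T$ a set of flat characters of measure at least $p(T)/4$.

\medskip\noindent\emph{A length function on $N$.} Define
$$\rho_0(g)=\frac{\|p_{T/2}(\cdot\,g)-p_{T/2}\|_2}{\|p_{T/2}\|_2},\qquad U(r)=\{g\in N:\rho_0(g)\le r\}.$$
Then $\rho_0(gg')\le\rho_0(g)+\rho_0(g')$ and $\rho_0(g^{-1})=\rho_0(g)$. Moreover, $\rho_0(g)^2=2(1-p_T(g)/p(T))$. On $U(1)$ we therefore have $p_T\ge p(T)/2$, whence
\begin{equation}\label{U1}
|U(1)|\le2/p(T).
\end{equation}
As $p$ is log-convex and $T\ge2t$,
$$-\frac{p'(T)}{p(T)}\le\frac{\log(p(t)/p(T))}{T-t}\le\frac{2h}T.$$
Put $\delta^2=4ht/T$. Using also the convexity of $p$, we get
\begin{equation}\label{energy}
\sum_g\mu(g)\rho_0(g)^2=-\frac{2p'(T)}{p(T)}\le\frac{\delta^2}t,\qquad
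\E\rho_0(Z_{t/2})^2=2\Big(1-\frac{p(T+t/2)}{p(T)}\Big)\le\frac{\delta^2}2.
\end{equation}
Thus $\Pp(Z_{t/2}\in U(\delta))\ge1/2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{Udelta}
|U(\delta)|\ge\frac1{4p(t)}.
\end{equation}

\medskip\noindent\emph{Sums of brackets.} Let
$$D=\{[g_1,\dots,g_j]:\ 1\le j\le\ell,\ g_1,\dots,g_j\in U(\delta)\}\supset U(\delta).$$
This set is symmetric and contains $0$. By (N2), $q\cdot D\subset U(W\delta)$ and $q\cdot(U(r)+U(r))\subset U(Wr)$. By induction on $i$,
$$q^{i+1}\cdot(2^iD)\subset U(W^{i+1}\delta).$$
Let $k=12(h+4)^2$ and $i=\lceil\log_2k\rceil$. Then $2^i\le h^{10}$, so $W^{i+1}\le h^{11\log_2W}$. On the other hand, $\delta^2\le h^{3-\kappa}$. If $\kappa\ge3+22\log_2W$, it follows that $W^{i+1}\delta\le1$.

Multiplication by $q$ is injective on $L$. So (\ref{U1}) and (\ref{Udelta}) give
$$|kD|\le|U(1)|\le\frac2{p(T)}\le\frac{2^{h+1}}{p(t)}\le2^{h+3}|D|.$$

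\medskip\noindent\emph{Conclusion.} By Lemma \ref{lem-regular}(ii), with $h+4$ in place of $h$, the set
$$S=\{\xi:\ \|\xi(a)\|\le1/4\text{ for all }a\in D\}$$
has measure at least $p(T)/4$. By (\ref{energy}) and Lemma \ref{lem-flat} with $\rho=\rho_0/\delta$, every $\xi\in S$ is $(t/4)$-flat. Proposition \ref{pro-flat} gives $\Psi\le4C_0/t$ on $S$. Hence $w(t)\ge e^{-4C_0}p(T)/4$, which proves (\ref{up}).\qed

\section{Return probability lower bounds}

\subsection{End of the proof of Theorem \ref{th-quant}}\label{sec-lowproof}

We now prove (\ref{low}). Put $T=h^\kappa t$ and assume that $w(T)>2^{-h}w(t)$. We show that the characters in
$$S=\{\xi:\Psi(\xi)\le3h/T\}$$
are numerous and flat. As $T\ge 2t$, outside $S$ we have
$$e^{-T\Psi}\le e^{-3h/2}e^{-t\Psi}\le2^{-h-1}e^{-t\Psi}.$$
Thus $w(T)\le|S|+w(T)/2$, that is,
\begin{equation}\label{Sbig}
|S|\ge w(T)/2.
\end{equation}

Set
$$\tau=32\cdot4^\ell C_0\,t,\qquad \Sigma(r)=\{\xi:\sigma_\tau(\xi)\le r\},\qquad\eta=\frac{\epsilon_0}{h+4},\qquad R=\frac3\eta.$$
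On $S$ we have $\sigma_\tau^2\le3h\tau/T=96\cdot4^\ell C_0h^{1-\kappa}$. Choose $\kappa$, depending only on $\ell$, so large that for all $h\ge2$ this gives
\begin{equation}\label{Ssmall}
S\subset\Sigma\big((2^\ell R)^{-\ell}\big)\subset\Sigma(\eta).
\end{equation}

\medskip\noindent\emph{A length function on $N$.} By Lemma \ref{lem-time},
\begin{equation}\label{psismall}
\psi\le\Psi\le4^\ell/\tau\le1/t\quad\text{on }\Sigma(\epsilon_0).
\end{equation}
Let $D=\Sigma(\eta)$, so that $(h+4)D\subset\Sigma(\epsilon_0)$. By (\ref{psismall}), (\ref{Sbig}) and (\ref{Ssmall}),
$$|(h+4)D|\le|\Sigma(\epsilon_0)|\le4w(t)\le2^{h+2}w(T)\le2^{h+3}|D|.$$
Let $F\subset\Sigma(\epsilon_0)$ be given by Lemma \ref{lem-regular}(i), with $h+4$ in place of $h$. Define
$$\rho(g)=\sup_{\xi\in D}\br{\xi(g)}.$$
Clearly $\rho(g^m)\le|m|\rho(g)$. Apply the lemma to the homomorphisms $\xi\mapsto\xi(g)$, and use (\ref{psismall}). This gives
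\begin{equation}\label{LK}
\sum_g\mu(g)\rho(g)^2\le\frac8{|F|}\int_F\psi(\xi)\,d\xi\le\frac{8\cdot4^\ell}\tau=\frac1{4C_0t}.
\end{equation}

\medskip\noindent\emph{Brackets.} We claim that every $g$ with $\rho(g)\le1$ is $R$-Lipschitz at time $\tau$. If $\sigma_\tau(\xi)>\eta$, then $\br{\xi(g)}\le\sqrt2\le R\sigma_\tau(\xi)$. Otherwise, $m\xi\in D$ for $1\le m\le\eta/\sigma_\tau(\xi)$, so that $\|m\xi(g)\|\le1/4$ for these $m$. By (\ref{divide}), $\|\xi(g)\|\le\sigma_\tau(\xi)/(2\eta)$. Hence $\br{\xi(g)}\le R\sigma_\tau(\xi)$ in this case too.

Now let $\xi\in S$, and let $\rho(g_i)\le1$ for $1\le i\le j\le \ell$. By Lemma \ref{lem-lie} and (\ref{Ssmall}),
$$\br{\xi([g_1,\dots,g_j])}\le(2^\ell R)^\ell\sigma_\tau(\xi)\le1.$$

\medskip\noindent\emph{Conclusion.} By (\ref{LK}) and Lemma \ref{lem-flat}, every $\xi\in S$ is $C_0t$-flat. Proposition \ref{pro-flat} and (\ref{Sbig}) give $p(t)\ge w(T)/8$. This proves (\ref{low}).

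For the first inequality in (\ref{logs}), put $x=\log_2(4/w(t))\ge2$ and $h=\lceil x\rceil\le x^2$. Then $2^{-h}p(t)\le w(t)$, so (\ref{up}) gives $p(x^{2\kappa}t)\le Cw(t)$. The second inequality follows from (\ref{low}) in the same way.\qed

\subsection{Groups of polynomial growth}

Since Theorem \ref{th-quant} holds for all symmetric measures, passing to a subgroup of finite index takes only the following lemma.

\begin{lem}\label{lem-index}
Let $G$ and $\mu$ be as in {\em Theorem \ref{th-main}}. There is $C=C(G,N,\cT,\mu)$ such that, for all $t>0$,
$$|\cT|^{-1}p_{\mu_N}(Ct)\le p_\mu(t)\le p_{\mu_N}(t/C).$$
\end{lem}

\begin{proof}
For $f\in\ell^2(G)$ and $x\in\cT$, define $f_x\in\ell^2(N)$ by $f_x(y)=f(yx)$. Let $\bar f$ be the mean of the $f_x$, and put $\mathcal R(f)=\sum_x\|f_x-\bar f\|_2^2$. We have
$$\cE_\mu(f)=\frac12\sum_{x\in\cT}\sum_g\mu(g)\,\|f_{x_g}(\cdot\,c(x,g))-f_x\|_2^2.$$
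If every $f_x$ is replaced by $\bar f$, this sum becomes $|\cT|\,\cE_{\mu_N}(\bar f)$. Also, since the support of $\mu$ generates $G$,
$$\mathcal R(f)\le\sum_x\|f_x-f_e\|_2^2\le\sum_x\|f(\cdot\,x)-f\|_2^2\le C\cE_\mu(f).$$
By the triangle inequality, $\cE_\mu(f)\asymp|\cT|\,\cE_{\mu_N}(\bar f)+\mathcal R(f)$.

Let $A$ be the operator associated with the form on the right. It is the direct sum of the operator of $\cE_{\mu_N}$ and of the identity on $|\cT|-1$ copies of $\ell^2(N)$. So $\Tr e^{-tA}=p_{\mu_N}(t)+(|\cT|-1)e^{-t}$, which lies between $p_{\mu_N}(t)$ and $|\cT|p_{\mu_N}(t)$. The corresponding trace for $\cE_\mu$ is $|\cT|p_\mu(t)$. Now apply (\ref{trace}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
By Lemma \ref{lem-index} and (\ref{disc}), it suffices to prove the statements with $p=p_{\mu_N}$ in place of $\mu^{(2n)}(e)$. Let $(f_1,f_2)$ be either $(p,w)$ or $(w,p)$. Both functions are non-increasing and at most $1$. Write $M=h^\kappa$.

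(i) As $V$ is doubling, $\sup_tV(Mt)/V(t)$ grows at most polynomially in $h$. Suppose that $f_1\le C_1/V$, and fix $h$ such that $V(Mt)\le2^hV(t)$ for all $t\ge1$. By Theorem \ref{th-quant}, the function $u=f_2V$ satisfies
$$u(Mt)\le\max\{2^hCC_1,\ u(t)\}.$$
It is bounded on $[1,M]$, and hence on $[1,\infty)$. Thus $f_2=O(1/V)$.

Suppose in addition that $f_1\ge c_1/V$. For $h$ large enough, we then have $f_1(Mt)>2^{-h}f_1(t)$ for all $t\ge1$. By Theorem \ref{th-quant}, $Cf_2(t)\ge f_1(Mt)\ge c/V(t)$.

(ii) By (i), each bound $f_1(t)=O(t^{-\beta})$ passes to $f_2$. So the upper limits agree. Suppose next that $f_1(t)\ge t^{-\beta}$ for all large $t$, and take $h=\lceil(\beta+1)\log_2t\rceil$. For large $t$ we have $f_1(Mt)\ge(Mt)^{-\beta}>2^{-h}$. Hence $f_2(t)\ge c\,t^{-\beta}(\log t)^{-\kappa\beta}$, and the lower limits agree.
\end{proof}

\section{Proofs regarding convex bodies}

Constants may now depend on the group and on $\mu$. We regard $\zeta\in\mathfrak n^*$ as an element of $\hL$ by reducing its values modulo $1$. The polar of a convex body $K$ is denoted by $K^\circ$. By John's theorem, $\vol(K)\vol(K^\circ)\asymp1$ for symmetric convex bodies in $\mathfrak n$.

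\subsection{Proof of Theorem \ref{th-convex}}

The set $\mathcal Z_t=\{Q\le1/t\}$ is a compact symmetric neighborhood of $0$, contained in the ball of radius $t^{-1/2}$. So $K_t$ is a symmetric convex body which contains the ball of radius $t^{1/2}$. Put $V(t)=\vol(B_t)$. For large $t$, (\ref{F}) gives $\mathcal Z_t\subset\lambda\mathcal Z_{2t}$. Hence $K_{2t}\subset\lambda K_t$ and $B_{2t}\subset\lambda^\ell B_t$, so $V$ is doubling. By (\ref{disc}), it suffices to prove that $p(t)\asymp1/V(t)$ for large $t$.

\medskip\noindent\emph{The lower bound.} Choose $\zeta_1,\dots,\zeta_d\in\mathcal Z_t$ with determinant of maximal absolute value. By Cramer's rule, each element of $\mathcal Z_t$ is a combination of the $\zeta_i$ with coefficients in $[-1,1]$. So the norm with unit ball $K_t$ satisfies $\|x\|_{K_t}\le\sum_i|\zeta_i(x)|$. For $\theta(g)=\min\{1,\|g\|_{K_t}\}$, this gives
$$\sum_g\mu(g)\theta(g)^2\le d\sum_iQ(\zeta_i)\le d^2/t.$$
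By homogeneity, each $\zeta\in B_t^\circ$ satisfies $|\zeta([x_1,\dots,x_j])|\le\prod_i\|x_i\|_{K_t}$. It is therefore $(t/d^2)$-flat. For large $t$, the set $B_t^\circ$ embeds in $\hL$. Proposition \ref{pro-flat} and the doubling property give $p(t)\ge c/V(t)$.

\medskip\noindent\emph{The upper bound.} Let $L_0$ be the additive group generated by $N$. It has finite index $m$ in $L$. Let $u$ be the uniform measure on a finite symmetric subset of $N$ which generates $L_0$ additively. By (\ref{comp}), it suffices to bound the return probability of $(\mu+u)/2$. From now on, $\psi,\sigma_t,\Psi$ and $w$ refer to this measure, while $Q$ is unchanged.

Let $\zeta$ be small and put $\zeta_1=2\lambda\zeta$. By (\ref{F}),
$$Q(\zeta)\le Q(\zeta_1)\le2\big(Q(\zeta_1)-Q(\zeta_1/\lambda)\big)\le2|\zeta_1|^2+2\sum_{|\zeta(g)|\le1/2}\mu(g)\zeta_1(g)^2\le C\psi(\zeta).$$
The continuous function $\psi$ vanishes exactly on the finite group $H$ of characters which are trivial on $L_0$, and it is $H$-invariant. So there is $C_1\ge1$ such that every $\xi$ with $\psi(\xi)$ small enough can be written as
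\begin{equation}\label{lift}
\xi=\xi_0+\zeta,\qquad\xi_0\in H,\quad\zeta\in\mathfrak n^*,\quad Q(\zeta)\le C_1\psi(\xi).
\end{equation}

Fix a basis of $L_0$. Let $E\subset L_0$ be the set of vectors with coordinates in $\{-1,0,1\}$. Let $A\subset L_0$ be the set of coordinatewise integer parts of points of $K_t$. For large $t$ we have $E\subset K_t$, and therefore
$$E\subset A\subset2K_t,\qquad K_t\subset2\conv(A).$$
Each point of $A$ is joined to $0$ by a path in $A$ with increments in $E$, as one sees by taking integer parts along a segment.

We claim that for large $t$, each $x\in A$ is $C_2$-Lipschitz at time $t$, with $C_2$ independent of $t$. Note that $\sigma_t^2\ge1-e^{-t\psi}\ge\frac12\min\{1,t\psi\}$. So there is nothing to prove for those $\xi$ with $C_1t\psi(\xi)>1$. For the others, (\ref{lift}) applies and $tQ(\zeta)\le1$. Since $Q(s\zeta)\le s^2Q(\zeta)$ for $s\ge1$, we have $(tQ(\zeta))^{-1/2}\zeta\in\mathcal Z_t$ if $\zeta\ne0$. As $\xi_0(x)=0$ and $x\in2K_t$,
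$$\|\xi(x)\|^2\le\zeta(x)^2\le4tQ(\zeta)\le8C_1\sigma_t(\xi)^2.$$
This proves the claim.

Now let $\Psi(\xi)\le\epsilon/t$, where $\epsilon$ is a small constant, and write $\xi$ as in (\ref{lift}). Then $\sigma_t(\xi)^2\le\epsilon$ and $m\xi=m\zeta$ in $\hL$. By Lemma \ref{lem-lie}, if $\epsilon$ is small enough, the real multilinear forms $f_j(x_1,\dots,x_j)=m\zeta([x_1,\dots,x_j])$, $j\le\ell$, satisfy
$$\|f_j\|\le1/4\quad\text{on }A^j.$$
Since $|\zeta|^2\le C_1\epsilon/t$, we also have $|f_j|\le1/4$ on $E^j$ for large $t$.

Suppose that a real linear form $f$ satisfies $|f|\le1/4$ on $E$ and $\|f\|\le1/4$ on $A$. Following the paths described above, and arguing as for (\ref{divide}), we see that $|f|\le1/4$ on $A$. Apply this to one variable of $f_j$ at a time. It gives $|f_j|\le1/4$ on $A^j$, and hence $|f_j|\le2^j/4$ on $K_t^j$. Thus $\zeta\in2^\ell B_t^\circ$.

We have shown that, for large $t$,
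$$|\{\Psi\le\epsilon/t\}|\le C|H|\vol(B_t^\circ)\le C/V(t).$$
By the doubling property, $|\{\Psi\le2^i/t\}|\le C^{i+1}/V(t)$ for all $i\ge0$ and $t\ge1$. Summing over dyadic level sets of $\Psi$ gives $w(t)\le C/V(t)$. Theorem \ref{th-main}(i) concludes the proof.\qed

\subsection{Proof of Corollary \ref{cor-powers}}

Put $v_{i,x}=xs_i^mx^{-1}\in N$. For $r\in\Z$, write $r=ma(r)+b(r)$, where $a(r)$ is $r/m$ rounded toward zero. Then
$$c(x,s_i^r)=v_{i,x}^{a(r)}\,c(x,s_i^{b(r)}),$$
and the last factor takes finitely many values.

Let $u$ be the uniform measure on a finite symmetric generating set of $N$. Let $\nu$ be the average of $u$ and of the laws of the $v_{i,x}^{a(r)}$, where $r$ has law $\mu_i$. By Schreier's lemma, the support of $\mu_N$ generates $N$. So the triangle inequality gives $\cE_\nu\asymp\cE_{\mu_N}$. By Lemma \ref{lem-index}, (\ref{comp}) and (\ref{disc}), it suffices to treat $\nu$.

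Since $|a(r)|\le|r|\le m(|a(r)|+1)$, the function $Q$ of $\nu$ satisfies
$$Q(\zeta)\asymp|\zeta|^2+\sum_{i,x}Q_i(\zeta(v_{i,x})).$$
Iterating the hypothesis on the $Q_i$ shows that $Q$ satisfies (\ref{F}). It also shows that, for large $t$, the set $\{Q\le1/t\}$ lies between two constant multiples of
$$\{\zeta:\ F_v(t)|\zeta(v)|\le1\text{ for all $v$ in the list}\}.$$
Hence $K_t$ lies between two constant multiples of $\conv\{\pm F_v(t)v\}$, and $B_t$ between two constant multiples of $\conv\{\pm F_c(t)c\}$. The volume of the latter body is comparable to
$$\max_{c_1,\dots,c_d}|\det(c_1,\dots,c_d)|\,F_{c_1}(t)\cdots F_{c_d}(t).$$
These determinants take finitely many values. Theorem \ref{th-convex} gives the result.\qed

\section{Proof of Theorem \ref{th-counter}}

Let $a,b$ be the standard generators of the Heisenberg group $H_3(\Z)$, and let $c=[a,b]$. This central element is also the group commutator of $a$ and $b$. The idea is to use the Chinese remainder theorem to imitate a product of $m$ Heisenberg groups. On such a product, the symbol underestimates the effect of the centers by a factor of about $\sqrt m$.

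\subsection{The measure}

For a large integer $m$, let $R=m^7$. Choose distinct primes $r_1,\dots,r_m$ in $(R^2,2R^2)$, and put $P=r_1\cdots r_m$ and $Y=PR^2$. Note that $\log Y=O(m\log m)$. Let $e_i\in[0,P)$ be the integer congruent to $1$ modulo $r_i$ and to $0$ modulo the other $r_{i'}$.

Let $\nu_m$ be the law of an element equal to
$$a^{ke_i},\qquad b^{ke_i}\qquad\text{or}\qquad c^{k'P},$$
each with probability $1/3$. Here $i\in\{1,\dots,m\}$, $k\in[-R,R]$ and $k'\in[-Y,Y]$ are independent uniform integers.

Let $u$ be uniform on $\{a^{\pm1},b^{\pm1}\}$ and set
$$\mu=\gamma_0u+\sum_{n\ge1}\gamma_n\nu_{m_n},$$
with the following inductive choices. Take $\gamma_1=1/4$. Given $\gamma_n$, choose $m_n$ so large that $\gamma_n\ge(\log m_n)^{-1/2}$, and that the preceding components are carried by powers of $a,b,c$ with exponents in $[-m_n,m_n]$. Then put $\gamma_{n+1}=\gamma_n/(2m_n)$. Finally, let $\gamma_0=1-\sum_{n\ge1}\gamma_n$. The components after the $n$-th have total mass at most $1/m_n$.

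Fix a large $n$, and write $m=m_n$ and $t=m(\log m)^2$.

\subsection{An upper bound for $p$}

Let $\nu$ be the measure on $H_3(\Z/r_i\Z)$ which is the average of the laws of $a^k$ and $b^k$, with $k$ uniform in $[-R,R]$. For $|k|\le R$, there are more than $R$ ways to write $k=k_1+k_2$ with $|k_1|,|k_2|\le R$. Averaging the triangle inequality over them gives
$$\|f(\cdot\,a^k)-f\|_2^2\le C\cE_\nu(f),$$
with $C$ absolute. The same holds for $b^k$.

The set $F=\{a^xb^yc^z:\ 0\le x,y<R,\ 0\le z<R^2\}$ has $R^4$ elements in $H_3(\Z/r_i\Z)$. Write $z=z_1R+z_0$ with $0\le z_0,z_1<R$. Then $c^z$ is the product of the commutator of $a^R$ and $b^{z_1}$ with the commutator of $a$ and $b^{z_0}$. So each element of $F$ is a product of ten powers $a^k$ or $b^k$ with $|k|\le R$. The Dirichlet form of the uniform measure on $F\cup F^{-1}$ is therefore at most $C\cE_\nu$. By (\ref{comp}),
\begin{equation}\label{onefactor}
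p_\nu(s)\le e^{-s/C}+R^{-4}\quad\text{for all }s>0.
\end{equation}

Again by (\ref{comp}), $p_\mu(t)\le p_{\nu_m}(s)$ with $s=\gamma_nt\ge m(\log m)^{3/2}$. Consider the walk driven by $\nu_m$. Its jumps $c^{k'P}$ are central, trivial modulo $P$, and independent of the other jumps. Modulo $P$, the walk consists of $m$ independent walks on the groups $H_3(\Z/r_i\Z)$, each driven by $\nu$ at rate $2/(3m)$.

A return to $e$ requires all these $m$ walks to return. If at least one central jump has occurred, it also prescribes the value of $k'$ in the first such jump, given all the other jumps. By (\ref{onefactor}), for large $m$,
\begin{equation}\label{pcounter}
p_\mu(t)\le e^{-s/3}+\frac1Y\Big(e^{-2s/(3Cm)}+R^{-4}\Big)^m\le\frac{2^{m+1}\,m^{-28m}}Y.
\end{equation}

\subsection{A lower bound for $w$}

Put $e_0=1$. Let $S$ be the set of $\xi\in\hL$ such that
$$\|P\xi(c)\|\le\frac1{mY},\qquad \|e_i\xi(x)\|\le\frac1{m^2R}\quad\text{for }x\in\{a,b,c\},\ 0\le i\le m.$$
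A set of the form $\{\xi:\|\xi(x_i)\|\le\delta_i\text{ for all }i\}$, with $\delta_i\le1/2$, has measure at least $\prod_i\delta_i$. Indeed, by averaging, some box with sides $\delta_i$ has a preimage of at least this measure under $\xi\mapsto(\xi(x_i))_i$, and the set contains a translate of that preimage. Therefore
$$|S|\ge m^{-27m-28}/Y.$$

Let $\xi\in S$, and let $g,g'$ be independent with law $\mu$. Exclude the event that one of them comes from a component after the $n$-th. Exclude also the event that both come from $\nu_m$ with the same index $i$. Together these have probability at most $3/m$.

In all remaining cases, $\|\xi(g)\|\le1/m$ and $\|\xi([g,g'])\|\le1/m$. This is immediate from the definition of $S$, except for the brackets $\pm k_1k_2e_ie_{i'}\,c$ with $i\ne i'$ and $|k_1|,|k_2|\le R$. For those, $k_1k_2e_ie_{i'}$ is $P$ times an integer of absolute value at most $R^2P=Y$, so the bound holds as well.

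Thus $\E\|\xi(g)\|\le C/m$ and $\E\|\xi([g,g'])\|\le C/m$. Expand $X^1_s$ and $[X^1_s,X^2_s]$ over the jumps, and use $\br\alpha^2\le C\|\alpha\|$. This gives, for all $s>0$,
$$\sigma_s(\xi)^2\le C\min\{1,\ (s+s^2)/m\}\le Cs/\sqrt m.$$
So $\Psi\le C/\sqrt m$ on $S$, and $w(m^{3/2})\ge e^{-Cm}|S|$. Together with (\ref{pcounter}),
$$\frac{w(m^{3/2})}{p_\mu(t)}\ge e^{-C'm}\,m^{m-28}\longrightarrow\infty\qquad(n\to\infty).$$

Finally, $p_\mu(t)\ge e^{-t}$ and $t=m(\log m)^2$. So for $\beta<1/2$ and large $n$, we have $At[\log_2(4/p_\mu(t))]^\beta\le m^{3/2}$. As $w$ is non-increasing, Theorem \ref{th-counter} follows.\qed

\end{document}
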